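\documentclass[11pt,reqno]{article}
\usepackage{fullpage,enumerate,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumptions}
\newtheorem{problem}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cD{\mathcal{D}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}

\title{A characterisation of the stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the flows of random measures on $\R^d$ that have independent increments, are local, are invariant under the Galilean group and time reversal, and average to the heat kernel. Besides the heat flow itself, the only ones are the solutions of the multiplicative stochastic heat equation when $d=1$ and the critical stochastic heat flows when $d=2$. There are no others when $d\ge3$. We assume one finite moment of order above two (above three if $d=1$), but no continuity and no formula for any moment beyond the first.
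\end{abstract}

\section{Introduction}

\subsection{Setup and main result}

The \textbf{stochastic heat equation}
\begin{equation}\label{eq:she}
\partial_t Z=\tfrac12\Delta Z+\beta Z\xi,
\end{equation}
with $\xi$ a space-time white noise, describes diffusion through a rapidly changing random medium. In one dimension its logarithm solves the KPZ equation, and it is the scaling limit of many growth and polymer models (\cite{BG,AKQ}). In two dimensions the equation has no classical meaning. Its place is taken by the \textbf{critical stochastic heat flow} (SHF), a one-parameter family of measure-valued processes constructed by Caravenna, Sun and Zygouras \cite{CSZ} after the moment computations of \cite{BC98,GQT}. The SHF is now known to be the limit of a variety of models (\cite{CSZ,Tsai,DHP}); see \cite{CSZnotes} for a survey.

There has been much interest in describing the SHF without reference to an approximation. Tsai \cite{Tsai} proved that it is the only continuous flow with independent increments whose first four moments are those of the delta-Bose gas, and Parekh \cite{Parekh} treated the one-dimensional analogue. Martingale problems were formulated by Nakashima \cite{Nak} and Chen \cite{Chen}. Each of these descriptions contains explicit formulas that were first computed from a model. Tsai \cite[Remark 1.4]{Tsai} suggests trading the third and fourth moment formulas for a bound on a centred moment, but the second moment remains an input. So it has been unclear whether qualitative properties alone single out the SHF, as they do for SLE \cite{Schramm} and for the Gaussian free field \cite{BPR}, or whether there are further flows with the same properties, in the plane or in higher dimensions. We answer this question by carrying over to flows the method of Berestycki, Powell and Ray \cite{BPR}.

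Let $p_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$. We write $P_t$ both for the heat semigroup $e^{t\Delta/2}$ and for the measure $p_t(y-x)\,dx\,dy$ on $\R^d\times\R^d$, and $P^U_t$ for the corresponding measure when Brownian motion is killed on leaving an open set $U$. For measures $A,B$ on $\R^d\times\R^d$ we set $A(f,g)=\int f(x)g(y)A(dx,dy)$ and
\[
(AP_\eps B)(f,g)=\int f(x)\,A(dx,dy)\,p_\eps(x'-y)\,B(dx',dy')\,g(y').
\]
Longer products, such as $P_\eps AP_{\eps'}B$, are defined in the same way.

Let $Z=(Z_{s,t})_{s<t}$ be a family of random nonnegative locally finite measures on $\R^d\times\R^d$, and put $Z_t=Z_{0,t}$. One should think of $Z_{s,t}(dx,dy)$ as the total weight of the paths going from $dx$ at time $s$ to $dy$ at time $t$. Equality in law always refers to finite-dimensional distributions.

\begin{assumption}\label{ass}
We require the following four properties.
\begin{enumerate}[(i)]
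\item \textbf{(Moments.)} $\E[Z_{s,t}]=P_{t-s}$. There is $r>2$ such that $\E[Z_t(B)^r]<\infty$ for all $t>0$ and all bounded Borel sets $B$.
\item \textbf{(Flow with independent increments.)} If $t_0<\dots<t_m$, then $Z_{t_0,t_1},\dots,Z_{t_{m-1},t_m}$ are independent. Moreover $Z_{t_0,t_1}P_\eps Z_{t_1,t_2}\to Z_{t_0,t_2}$ vaguely in probability as $\eps\to0$.
\item \textbf{(Galilean invariance and time reversal.)} The law of $Z_{s,t}$ depends only on $t-s$. The law of
\[
Y_t(dx,dy):=Z_t(dx,dy)/p_t(y-x)
\]
is invariant under $(x,y)\mapsto(x+a,y+b)$ for all $a,b\in\R^d$, and under $(x,y)\mapsto(y,x)$.
\item \textbf{(Locality.)} Let $t>0$ and let $U_1,\dots,U_m$ be open cubes with disjoint closures. Then $Z_t$ can be coupled with independent random measures $Z^{U_1},\dots,Z^{U_m}$ such that $0\le Z^{U_i}\le Z_t$ and $\E[Z^{U_i}]=P_t^{U_i}$.
\end{enumerate}
\end{assumption}

Property (iv) is our domain Markov property. The measure $Z^U$ stands for the weight of the paths that stay in $U$, and paths confined to separate regions see independent environments. The deterministic family $Z_{s,t}=P_{t-s}$ satisfies the assumptions, and we call it the \textbf{heat flow}.

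\begin{defn}\label{def:shf}
Let $j$ be a smooth compactly supported probability density, let $j_\eta=\eta^{-d}j(\cdot/\eta)$, and let $\xi_\eta$ be the spatial convolution of $\xi$ with $j_\eta$. With $\mathbf E$ denoting expectation for a Brownian bridge $B$ from $(s,x)$ to $(t,y)$, set
\begin{equation}\label{eq:FK}
Z^\eta_{s,t}(dx,dy)=\mathbf E\Big[e^{\beta_\eta\int_s^t\xi_\eta(a,B_a)da-\frac12\beta_\eta^2(t-s)\|j_\eta\|_{L^2}^2}\Big]\,P_{t-s}(dx,dy).
\end{equation}
Let $d=2$, $\theta\in\R$ and $\beta_\eta^2=2\pi|\log\eta|^{-1}+\pi(\theta+c_j)|\log\eta|^{-2}$, where $c_j$ is the constant given in \cite{Tsai}. Then $Z^\eta$ converges in law as $\eta\to0$ \cite[Proposition 1.5]{Tsai}, and the limit is called $\mathrm{SHF}(\theta)$.
\end{defn}

We check in Section \ref{sec:concl} that $\mathrm{SHF}(\theta)$ satisfies Assumptions \ref{ass}. Our main theorem says that the list of examples is now complete.

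\begin{thm}\label{thm:2d}
Let $d=2$ and let $Z$ satisfy Assumptions \ref{ass}. Then either $Z$ is the heat flow, or $Z$ has the law of $\mathrm{SHF}(\theta)$ for a unique $\theta\in\R$.
\end{thm}

\subsection{Role of our assumptions}

The mean in (i) is essentially a normalisation, since (iii) already makes $\E[Z_t]$ a multiple of $P_t$. Nothing is assumed about the form of the covariance, about continuity in time, or about scaling or rotations. On the other hand, (iii) and (iv) do not appear among the axioms of \cite{Tsai}, so neither characterisation formally contains the other.

Locality cannot be removed. For fixed $\eta$, the flow \eqref{eq:FK} satisfies (i)--(iii) in every dimension, and there is one such flow for each mollifier and each coupling constant. To see why some symmetry is needed, one may think of the sticky flows of Le Jan and Raimond \cite{LJR}. These are random Markov kernels with independent increments that average to the heat kernel, and they are very different from solutions of \eqref{eq:she}.

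The strict inequality $r>2$ is used throughout, and we make no claim about flows with heavier tails. It is a purely qualitative hypothesis at macroscopic scales. The bounds that we need at small scales are deduced from it in Proposition \ref{prop:small}.

\subsection{The other dimensions}

When $d=1$ and $\beta_\eta=\beta>0$, the measures \eqref{eq:FK} converge to the fundamental solution of \eqref{eq:she} (\cite{BC95,AJRS}), which we call $\mathrm{SHE}(\beta)$.

\begin{thm}\label{thm:1d}
Let $d=1$ and let $Z$ satisfy Assumptions \ref{ass} with $r>3$. Then either $Z$ is the heat flow, or $Z$ has the law of $\mathrm{SHE}(\beta)$ for a unique $\beta>0$.
\end{thm}

The exponent $3$ reflects a real obstruction: if $\xi$ in \eqref{eq:she} is replaced by a compensated Poisson noise, the one-dimensional solution has moments of every order below $3$ \cite{BCL}.

\begin{thm}\label{thm:3d}
Let $d\ge3$ and let $Z$ satisfy Assumptions \ref{ass}. Then $Z$ is the heat flow.
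\end{thm}

The interesting case is $d=3$. There the Laplacian admits point interactions, just as it does in the plane, so there is a natural candidate for the second moment of a three-dimensional SHF. The theorem shows that no flow satisfying our assumptions has this second moment.

\subsection{Outline}

The proof in \cite{BPR} has two stages. First, the Markov property and the symmetries force the two-point function to solve a linear equation off the diagonal, which determines it up to one parameter. Second, the field is cut into many small independent increments, and a higher moment shows that none of them is large, so that the two-point function determines the law. We follow the same plan.

The first stage occupies Section \ref{sec:two}. We show that the second moment of $Z$ is generated by a self-adjoint operator that agrees with the Laplacian away from the diagonal, and is therefore a point interaction.

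The second stage, in Section \ref{sec:law}, is the harder one. In \cite{BPR} it ends with L\'evy's characterisation of Brownian motion. The SHF is a black noise \cite{GT}, so there is no driving Brownian motion to recover, and we use instead Lindeberg's exchange of time increments, as in \cite{Tsai}. There, the error is controlled through the explicit fourth moment. We have no such formula, and must bound a fractional moment of a product of very many singular random measures. We do so by keeping the randomness only on a fat Cantor set of times. The gaps of this set are too small to be noticed in $L^2$, but they smooth the product at every scale.

Theorems \ref{thm:2d} and \ref{thm:1d} are deduced in Section \ref{sec:concl}. Section \ref{sec:3d} proves Theorem \ref{thm:3d} by showing that a three-dimensional point interaction could be detected by observing only one of the two interacting paths. Section \ref{sec:open} lists some questions.

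\section{Moments and the two-point function}\label{sec:two}

From now on $Z$ satisfies Assumptions \ref{ass}. We write $\|\cdot\|_q$ for the norm of $L^q(\P)$, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_{L^2}$ for the inner product and norm of $L^2(\R^d)$. Constants $c,C$ may depend on the law of $Z$ and may change from line to line. The assumptions are preserved by the rescaling
\begin{equation}\label{eq:scale}
Z^{(\ell)}_{s,t}(B)=\ell^{-d}Z_{\ell^2s,\ell^2t}(\ell B),\qquad \ell>0.
\end{equation}

\subsection{Averaging over time intervals}

By (ii) and induction, $Z_{s,t}$ is almost surely a measurable function of the increments of $Z$ along any partition of $[s,t]$. Averaging out some increments replaces them by heat kernels. For the SHF this was observed by Clark and Mian \cite{CM}.

\begin{lemma}\label{lem:cond}
Let $t_0<\dots<t_m$ and let $J\subset\{1,\dots,m\}$ contain no two consecutive integers. Put $A_j=Z_{t_{j-1},t_j}$ if $j\in J$, and $A_j=P_{t_j-t_{j-1}}$ otherwise. Then
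\[
\E[Z_{t_0,t_m}\mid A_j,\ j\in J]=A_1A_2\cdots A_m .
\]
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being clear. Let $f,g\in C_c(\R^d)$ be nonnegative. The variables $X_\eps=(Z_{t_0,t_{m-1}}P_\eps Z_{t_{m-1},t_m})(f,g)$ are nonnegative, they converge in probability to $Z_{t_0,t_m}(f,g)$, and their means converge to its mean. Hence they converge in $L^1$. By independence and the induction hypothesis, the conditional expectation of $X_\eps$ is $(A_1\cdots A_{m-1}P_\eps A_m)(f,g)$. One of $A_{m-1},A_m$ is a heat kernel $P_\gamma$, and the effect of $P_\eps$ is to change it into $P_{\gamma+\eps}$. Since $p_\gamma\le(1+\eps/\gamma)^{d/2}p_{\gamma+\eps}$ and the means converge, this expression tends to $(A_1\cdots A_m)(f,g)$ in $L^1$.
\end{proof}

\subsection{Estimates at small scales}

Independent increments multiply, so a large moment at a small scale would produce an enormous one at a fixed scale. This supermultiplicativity, familiar from directed polymers, gives the following uniform bounds.

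\begin{prop}\label{prop:small}
For each $T\ge1$ there is $C$ such that, whenever $0<\eps\le t\le T$ and $b$ is a cube of side at least $\sqrt t$,
\begin{equation}\label{eq:small}
\|Z_t(b\times\R^d)\|_r\le C|b|,\qquad \|Z_t(1,p_\eps)\|_r\le C(t/\eps)^{d/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $b_0=[0,\sqrt t]^d$, $B=[0,\sqrt T]^d$ and $N=\lfloor T/t\rfloor$. We condition $Z_{3T}(B\times B)$ on the increments $A_j=Z_{(2j-1)t,2jt}$, $1\le j\le N$, and apply Lemma \ref{lem:cond}. The last gap has length $\gamma=3T-2Nt\in[T,3T]$. For some $c=c(d)>0$ and all $x,y\in b_0$ we have $P_t1_B(x)\ge c$, $P_\gamma1_B(x)\ge c$ and $p_t(y-x)\ge ct^{-d/2}$. Therefore
\[
\E[Z_{3T}(B\times B)\mid A_1,\dots,A_N]\ge c^{N+1}t^{d/2}\prod_{j=1}^N t^{-d/2}A_j(b_0\times b_0).
\]
The factors are independent and identically distributed, so Jensen's inequality gives
\[
\|t^{-d/2}Z_t(b_0\times b_0)\|_r\le\big(c^{-N-1}t^{-d/2}\|Z_{3T}(B\times B)\|_r\big)^{1/N}\le C,
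\]
where we used $t>T/(N+1)$. Thus $\|Y_t(b_0\times b_0)\|_r\le Ct^d$. By (iii) the same bound holds for any two translates $b',b''$ of $b_0$, and hence
\[
\|Z_t(b'\times b'')\|_r\le Ct^{d/2}\exp\big(-\operatorname{dist}(b',b'')^2/2t\big).
\]
Summing over a tiling of $\R^d$ gives the first bound in \eqref{eq:small}, and also $\|Z_t(1,p_t)\|_r\le C$. The second bound follows because $p_\eps\le(t/\eps)^{d/2}p_t$.
\end{proof}

\subsection{Properties of the two-point kernel}

Let $Q_t=\E[Z_t\otimes Z_t]$, a measure in the variables $(x_1,y_1),(x_2,y_2)$. We use the coordinates
\[
\bar x=\tfrac12(x_1+x_2),\quad u=x_1-x_2,\quad \bar y=\tfrac12(y_1+y_2),\quad v=y_1-y_2.
\]
As $Y_t$ is stationary on $\R^{2d}$, we have $\E[Y_t\otimes Y_t]=d\bar x\,d\bar y\,\Gamma_t(du,dv)$ for a locally finite measure $\Gamma_t$. Since $p_t(y_1-x_1)p_t(y_2-x_2)=p_{t/2}(\bar y-\bar x)p_{2t}(v-u)$, this gives
\begin{equation}\label{eq:K}
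Q_t=P_{t/2}(d\bar x,d\bar y)\,K_t(du,dv),\qquad K_t:=p_{2t}(v-u)\,\Gamma_t .
\end{equation}
We call $K_t$ the \emph{two-point kernel}. For the heat flow it is $P_{2t}=e^{t\Delta}$. It is invariant under $(u,v)\mapsto(v,u)$, by time reversal, and under $(u,v)\mapsto(-u,-v)$, by exchange of the two copies. For $\ph\in C_c(\R^d)$, let $K_t\ph$ be the measure $\int_v\ph(v)K_t(du,dv)$, and set $K_0\ph=\ph$.

\begin{lemma}[Semigroup property]\label{lem:semi}
For $\ph,\psi\in C_c(\R^d)$, the measure $K_t\ph$ has a density in $L^2$, whose norm is bounded on bounded time intervals. Moreover $K_{s+t}(\ph,\psi)=\langle K_s\ph,K_t\psi\rangle$.
\end{lemma}

\begin{proof}
The measure $Z_{0,s}P_\eps Z_{s,s+t}$ has the same law as $Z_{0,s}P_\eps Z_{s+\eps,s+t+\eps}$, which is a conditional expectation of $Z_{s+t+\eps}$. By \eqref{eq:small}, its integral against a function in $C_c(\R^{2d})$ is bounded in $L^r$ as $\eps\to0$. So the convergence in (ii) holds in $L^2$, and the second moment measures converge vaguely. In view of \eqref{eq:K}, this means that
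\begin{equation}\label{eq:CK2}
(K_sP_{2\eps}K_t)(\ph,\psi)\to K_{s+t}(\ph,\psi).
\end{equation}
If $s=t$ and $\ph=\psi\ge0$, the left-hand side is $\|P_\eps K_t\ph\|_{L^2}^2$. This stays bounded as $\eps\to0$, so $K_t\ph\in L^2$. The identity now follows from \eqref{eq:CK2}. Finally $\|K_t\ph\|_{L^2}^2=K_{2t}(\ph,\ph)$ is bounded on bounded time intervals by \eqref{eq:small}.
\end{proof}

The next lemma plays the part of the harmonicity of the two-point function in \cite{BPR}. Let $\cD=C_c^\infty(\R^d\setminus\{0\})$.

\begin{lemma}[Free motion off the diagonal]\label{lem:free}
For $\psi\in\cD$ we have $K_t\psi=\psi+t\Delta\psi+o(t)$ in $L^2$ as $t\to0$.
\end{lemma}

\begin{proof}
We claim that for small $t$ and all measurable $\chi$ with $|\chi|\le1$,
\begin{equation}\label{eq:offdiag}
|(K_t-P_{2t})(\psi,\chi)|\le Ce^{-c/t}.
\end{equation}
Let $\zeta\in C_c(\R^d)$ have integral one. The quantity to be bounded is the integral of $\zeta(\bar x)\psi(u)\chi(v)$ against $Q_t-P_t\otimes P_t$. The support of $\zeta(\bar x)\psi(u)$ is compact and avoids $\{x_1=x_2\}$. We cover it by finitely many products $b_1\times b_2$ of cubes, so small that the concentric open cubes $U_1,U_2$ of three times the side have disjoint closures. Let $Z^{U_1},Z^{U_2}$ be given by (iv), and let $\rho_i=(Z_t-Z^{U_i})(b_i\times\R^d)\ge0$. Then $\E[\rho_i]\le Ce^{-c/t}$ by the Brownian exit estimate, and $\|\rho_i\|_r\le C$ by \eqref{eq:small}. By interpolation, $\|\rho_i\|_2\le Ce^{-c/t}$.

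Both $Q_t$ and $P_t\otimes P_t$ dominate $\E[Z^{U_1}\otimes Z^{U_2}]=P^{U_1}_t\otimes P^{U_2}_t$. On $\{x_1\in b_1,x_2\in b_2\}$, the mass of the first difference is at most
\[
\E[\rho_1Z_t(b_2\times\R^d)+\rho_2Z_t(b_1\times\R^d)]\le Ce^{-c/t},
\]
and that of the second is also at most $Ce^{-c/t}$. This proves \eqref{eq:offdiag}. Consequently
\[
\|K_t\psi-P_{2t}\psi\|_{L^2}^2=K_{2t}(\psi,\psi)-2K_t(\psi,P_{2t}\psi)+P_{4t}(\psi,\psi)=O(e^{-c/t}),
\]
and the lemma follows because $P_{2t}=e^{t\Delta}$.
\end{proof}

\subsection{Identifying the two-point function}

Let $G_\lambda=\int_0^\infty e^{-\lambda t}p_{2t}\,dt$ be the Green's function of $\lambda-\Delta$.

\begin{prop}\label{prop:H}
There is a self-adjoint operator $H$ on $L^2(\R^d)$, bounded above, such that $K_t$ is the kernel of $e^{tH}$. Either $H=\Delta$ and $Z$ is the heat flow, or $d\le3$ and for all large $\lambda$,
\begin{equation}\label{eq:res}
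(\lambda-H)^{-1}F=(\lambda-\Delta)^{-1}F+\kappa(\lambda)\langle G_\lambda,F\rangle G_\lambda,
\end{equation}
where, for some $\lambda_0>0$ or $a\in\R$,
\[
\kappa(\lambda)=\frac{2\sqrt{\lambda\lambda_0}}{\sqrt\lambda-\sqrt{\lambda_0}}\ \ (d=1),\qquad
\kappa(\lambda)=\frac{4\pi}{\log(\lambda/\lambda_0)}\ \ (d=2),\qquad
\kappa(\lambda)=\frac{4\pi}{\sqrt\lambda-a}\ \ (d=3).
\]
\end{prop}

We use the following classical facts; see \cite[Chapters I.1, I.3 and I.5]{AGHH} and \cite[Chapter X]{RS}. The operator $\Delta|_\cD$ has finite deficiency indices, so all its self-adjoint extensions are bounded above. It is essentially self-adjoint if $d\ge4$. If $d\in\{2,3\}$, its self-adjoint extensions other than $\Delta$ are exactly those given by \eqref{eq:res}. On the half-line, the self-adjoint extensions of the second derivative on $C_c^\infty(0,\infty)$ are given by the Dirichlet condition and the Robin conditions $w'(0)=-aw(0)$, $a\in\R$.

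\begin{proof}
We first construct $H$, by an argument in the spirit of \cite{KL}. For $\ph,\psi\in\cD$ let $k_{\ph,\psi}(t)=\langle\ph,K_t\psi\rangle$. By Lemmas \ref{lem:semi} and \ref{lem:free},
\[
k_{\ph,\psi}(t+h)-k_{\ph,\psi}(t)=\langle K_t\ph,K_h\psi-\psi\rangle=h\,k_{\ph,\Delta\psi}(t)+o(h)
\]
as $h\downarrow0$, locally uniformly in $t\ge0$. Thus all these functions are continuous, and then smooth, with $k'_{\ph,\psi}=k_{\ph,\Delta\psi}$. By symmetry, also $k'_{\ph,\psi}=k_{\Delta\ph,\psi}$. Expanding $\|K_{t+h}\psi-K_t\psi-hK_t\Delta\psi\|_{L^2}^2$ in terms of $k_{\psi,\psi}$ and its derivatives shows that it is $o(h^2)$. So $t\mapsto K_t\psi$ is differentiable in $L^2$, with derivative $K_t\Delta\psi$.

We have $\langle K_s\Delta\ph,K_t\psi\rangle=\langle K_s\ph,K_t\Delta\psi\rangle$ for all $s,t\ge0$. Since $\cD$ is dense, the rule $K_t\psi\mapsto K_t\Delta\psi$ therefore defines a symmetric operator on the span of $\{K_t\psi:t\ge0,\psi\in\cD\}$. This operator commutes with complex conjugation, so it has a self-adjoint extension $H$. As $H$ extends $\Delta|_\cD$, it is bounded above. For $\ph,\psi\in\cD$ the function $s\mapsto\langle e^{(t-s)H}\ph,K_s\psi\rangle$ has zero derivative, so $K_t\psi=e^{tH}\psi$. By density and Lemma \ref{lem:semi}, $K_t(\ph,\psi)=\langle\ph,e^{tH}\psi\rangle$ for all $\ph,\psi\in C_c(\R^d)$.

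If $H=\Delta$ then $Q_t=P_t\otimes P_t$, so $Z_t$ has zero variance and $Z$ is the heat flow. The facts recalled above now finish the proof for $d\ge2$.

Let $d=1$. Since $H$ commutes with $u\mapsto-u$, it splits into an even and an odd part, each given by a boundary condition on the half-line. If $k_t^+$ and $k_t^-$ are the corresponding heat kernels, then $K_t$ has density
\[
\tfrac12\big(k_t^+(|u|,|v|)+\operatorname{sgn}(uv)\,k_t^-(|u|,|v|)\big).
\]
The Dirichlet kernel vanishes at $(0,0)$. The Robin kernel is
\[
p_{2t}(u-v)+p_{2t}(u+v)+2a\int_0^\infty e^{az}p_{2t}(u+v+z)\,dz,
\]
which is strictly positive at $(0,0)$. In all cases $\Gamma_t$ has a locally bounded density. But $\Gamma_t-du\,dv$ is the covariance of the stationary random measure $Y_t$, so it is positive definite. A positive definite distribution that is bounded near the origin has finite spectral measure, and is therefore a continuous function, nonnegative at the origin. Continuity forces $k^-_t(0,0)=0$, so the odd part is Dirichlet. Nonnegativity forces $k_t^+(0,0)\ge2p_{2t}(0)$, so the even part is Robin with $a\ge0$. Hence $H=\Delta+2a\delta_0$. This is $\Delta$ if $a=0$, and satisfies \eqref{eq:res} with $\lambda_0=a^2$ otherwise.
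\end{proof}

For $d\le2$, the number $\lambda_0$ is the unique positive eigenvalue of $H$, and the rescaling \eqref{eq:scale} multiplies it by $\ell^2$.

Suppose that $H\ne\Delta$. We record two consequences of \eqref{eq:res}. First, the resolvent kernel of $H$ dominates that of $\Delta$ for large $\lambda$, so the formula $e^{tH}=\lim_n(1-tH/n)^{-n}$ shows that
\begin{equation}\label{eq:D}
D_t:=K_t-P_{2t}\ge0,\qquad \int_0^\infty e^{-\lambda t}D_t(\ph,\psi)\,dt=\kappa(\lambda)\langle G_\lambda,\ph\rangle\langle G_\lambda,\psi\rangle .
\end{equation}
By monotone convergence, the identity holds for all nonnegative measurable $\ph,\psi$. Second, fix a large $\lambda$, and let $w=K_s\ph$ with $\ph\in L^2$ and $0<\tau\le s\le2$. By the spectral theorem, $F=(\lambda-H)w$ satisfies $\|F\|_{L^2}\le C_\tau\|\ph\|_{L^2}$. With $\sigma=\kappa(\lambda)\langle G_\lambda,F\rangle$, we then have
\begin{equation}\label{eq:dom}
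w=(\lambda-\Delta)^{-1}F+\sigma G_\lambda,\qquad \hat w(k)=\frac{\hat F(k)+\sigma}{\lambda+|k|^2},\qquad|\sigma|\le C_\tau\|\ph\|_{L^2}.
\end{equation}

\subsection{Variance estimates}

In this subsection $d\in\{1,2\}$ and $H\ne\Delta$.

\begin{lemma}\label{lem:var}
For all small $t$, all $\eps\le t$ and all nonnegative $\psi\in L^1\cap L^2$,
\[
\Var Z_t(1,\psi)\le Ct\|\psi\|_{L^2}^2,\qquad
\Var Z_t(1,p_\eps)\le\begin{cases}C\sqrt t&\text{if }d=1,\\ C\log(2t/\eps)/\log(1/t)&\text{if }d=2.\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\Psi(v)=\int\psi(y)\psi(y+v)dy$. By \eqref{eq:K}, $\Var Z_t(1,\psi)=D_t(1,\Psi)$. This is nondecreasing in $t$, because $Z_{-t,0}(1,\psi)$ is a conditional expectation of $Z_{-t',0}(1,\psi)$ when $t'>t$. Taking $\lambda=1/t$ in \eqref{eq:D}, and using $\langle G_\lambda,1\rangle=1/\lambda$, we get
\[
D_t(1,\Psi)\le e\lambda\int_t^\infty e^{-\lambda s}D_s(1,\Psi)\,ds\le e\,\kappa(1/t)\langle G_{1/t},\Psi\rangle .
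\]
The first bound follows from $\Psi\le\|\psi\|_{L^2}^2$. For $\psi=p_\eps$ we have $\langle G_{1/t},\Psi\rangle=\int_0^\infty e^{-s/t}(4\pi(s+\eps))^{-d/2}ds$, which gives the second.
\end{proof}

Let $X=Z_1(f,g)$ with $f,g\in C_c(\R^d)$. The \emph{influence} of an interval $I=(s,s+\eps)\subset(0,1)$ is
\[
\Inf(I)=\big\|X-\E[X\mid Z_{0,s},Z_{s+\eps,1}]\big\|_2^2,
\]
where an increment over an empty interval is omitted.

\begin{lemma}\label{lem:inf}
The influences of $(0,\tau)$ and $(1-\tau,1)$ tend to $0$ as $\tau\to0$. If $I\subset(\tau,1-\tau)$ has length $\eps$, then $\Inf(I)\le C\eps\log(2/\eps)$, where $C$ depends on $\tau,f,g$.
\end{lemma}

\begin{proof}
Let $\ph_{\bar x}(u)=f(\bar x+\frac u2)f(\bar x-\frac u2)$, and define $\psi_{\bar y}$ similarly from $g$. These functions are bounded in $L^2$, and vanish unless $\bar x,\bar y$ lie in a compact set. By Lemma \ref{lem:cond} and \eqref{eq:K},
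\[
\Inf(I)=\int\big\langle K_s\ph_{\bar x},\,D_\eps K_{1-s-\eps}\psi_{\bar y}\big\rangle\,P_{1/2}(d\bar x,d\bar y).
\]
The first claim follows because $D_\eps$ is symmetric and tends to $0$ strongly. For the second, let $w=K_s\ph_{\bar x}$ and $w'=K_{1-s-\eps}\psi_{\bar y}$, and write $D_\eps=(e^{\eps H}-1)+(1-e^{\eps\Delta})$. The first term contributes $O(\eps)$, since $\|Hw'\|_{L^2}\le C$. By \eqref{eq:dom},
\[
\langle w,(1-e^{\eps\Delta})w\rangle\le C\int_{\R^d}\min(1,\eps|k|^2)\,\frac{|\hat F(k)|^2+\sigma^2}{(\lambda+|k|^2)^2}\,dk\le C\eps\log(2/\eps).
\]
The same holds for $w'$, and we conclude by Cauchy--Schwarz.
\end{proof}

\section{The two-point function determines the law}\label{sec:law}

Throughout this section $d\in\{1,2\}$, $r>1+2/d$ and $H\neq\Delta$. Our aim is the following.

\begin{prop}\label{prop:unique}
If $Z$ and $Z'$ satisfy Assumptions \ref{ass} with $r>1+2/d$ and have the same operator $H$, then they have the same law.
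\end{prop}

\subsection{Bounds for a single increment}

We first show that one short increment has a small effect, however rough the functions against which it is tested.

\begin{lemma}\label{lem:block}
Let $2\le q<r$. Let $\mu,\nu$ be nonnegative jointly measurable random functions on $\R^d$ such that $\mu$, $\nu$ and $Z_\delta$ are independent, and such that $\|\mu(x)\|_q\le e^{-|x|}$ and $\|\nu(y)\|_q\le1$ for all $x,y$. Put $\Xi=(Z_\delta-P_\delta)(\mu,\nu)$ and $\ell=\sqrt\delta\log(1/\delta)$. Then for small $\delta$,
\[
\E[\Xi^2]\le C\delta,\qquad \E[|\Xi|^q]\le C\big(\delta^{q/2}+\ell^{d(q-1)}\big),
\]
where $C$ does not depend on $\mu$, $\nu$ or $\delta$.
\end{lemma}

\begin{proof}
For a Borel set $S$ let $\Xi_S=(Z_\delta-P_\delta)(\mu1_S,\nu)$ and $V_S=\E[\Xi_S^2\mid\mu,\nu]$. Then $V_S$ is at most the integral of $\mu(x_1)\mu(x_2)\nu(y_1)\nu(y_2)$ against $Q_\delta-P_\delta\otimes P_\delta$, since this measure is nonnegative by \eqref{eq:D}. By Minkowski's inequality, time reversal and Lemma \ref{lem:var},
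\begin{equation}\label{eq:V}
\|V_S\|_{q/2}\le\Var Z_\delta(e^{-|\cdot|},1)\le C\delta .
\end{equation}
Taking $S=\R^d$ gives the first bound.

Tile $\R^d$ by cubes $b$ of side $\ell$, and let $U_b$ be the concentric open cube of side $3\ell$. The tiles fall into $4^d$ classes, within each of which the $U_b$ have disjoint closures. By Fatou's lemma, it is enough to bound $\E[|\Xi_S|^q]$ when $S$ is a finite union of tiles from one class. Take the measures $Z^{U_b}$ of (iv) for these tiles, so that the whole coupling is independent of $(\mu,\nu)$.

Let $\omega_b=\sup_{x\in b}e^{-|x|}$, so that $\sum_b\omega_b\le C\ell^{-d}$. If $A$ is a nonnegative random measure independent of $(\mu,\nu)$, then Minkowski's inequality, applied conditionally on $A$, gives
\begin{equation}\label{eq:mink}
\|A(\mu1_b,\nu)\|_q\le\omega_b\|A(b\times\R^d)\|_q .
\end{equation}
Write $\Xi_S=\sum_b\xi_b+\rho$, where $\xi_b=(Z^{U_b}-P_\delta^{U_b})(\mu1_b,\nu)$. By \eqref{eq:mink} and \eqref{eq:small}, $\|\xi_b\|_q\le C\omega_b\ell^d$. The variable $(Z_\delta-Z^{U_b})(b\times\R^d)$ has mean at most $C\ell^de^{-\ell^2/2\delta}$ and $L^r$ norm at most $C\ell^d$. By interpolation its $L^q$ norm is at most $C\ell^d\delta$, so \eqref{eq:mink} gives $\|\rho\|_q\le C\delta$.

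Given $(\mu,\nu)$, the $\xi_b$ are independent and centred, and the sum of their variances is at most $2V_S+2\E[\rho^2\mid\mu,\nu]$. Rosenthal's inequality \cite{Ros} and \eqref{eq:V} now yield
\[
\E\Big[\Big|\sum_b\xi_b\Big|^q\Big]\le C\Big(\E[V_S^{q/2}]+\E[|\rho|^q]+\sum_b\E[|\xi_b|^q]\Big)\le C\big(\delta^{q/2}+\ell^{d(q-1)}\big).\qedhere
\]
\end{proof}

\subsection{Bounds for long products}

Fix $\tau\in(0,1/4)$ and let $n$ be large. Generation $0$ consists of the interval $[\tau,1-\tau]$. Generation $j$ is obtained by removing the open middle fraction $n^{-3}$ from each interval of generation $j-1$. It consists of $2^j$ intervals of a common length $s_j$, and two siblings are separated by a gap of length $\gamma_j=n^{-3}s_{j-1}$. For $1\le j\le n$,
\[
2^{-j-2}\le s_j\le2^{-j},\qquad 1\le s_j/\gamma_j\le n^3 .
\]
Let $I_1,\dots,I_N$ be the intervals of generation $n$ from left to right, so that $N=2^n$, and let $\delta=s_n$. Write $Z_I$ for the increment of $Z$ over $I$. By Lemma \ref{lem:cond},
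\begin{equation}\label{eq:prod}
Z^{[n]}:=\E[Z_1\mid Z_{I_1},\dots,Z_{I_N}]=P_\tau Z_{I_1}PZ_{I_2}P\cdots PZ_{I_N}P_\tau,
\end{equation}
where each $P$ is the heat kernel for the length of the corresponding gap.

\begin{lemma}\label{lem:cantor}
For $f,g\in C_c(\R^d)$ we have $\lim_{\tau\to0}\limsup_{n\to\infty}\|Z_1(f,g)-Z^{[n]}(f,g)\|_2=0$.
\end{lemma}

\begin{proof}
The variable $Z_1(f,g)$ is a function of the independent increments over the $I_k$, the gaps and the two end intervals. By the Efron--Stein inequality, applied conditionally on the $Z_{I_k}$, the square of the norm is at most the sum of the influences of the gaps and of the end intervals. By Lemma \ref{lem:inf}, the gaps contribute at most
\[
C\sum_{j=1}^n2^{j-1}\gamma_j\log(2/\gamma_j)\le C/n,
\]
and the contribution of the end intervals vanishes as $\tau\to0$.
\end{proof}

Let $f,g\in C_c(\R^d)$ be nonnegative. For each $k$ we can write $Z^{[n]}(f,g)=Z_{I_k}(\mu_k,\nu_k)$. Here $\mu_k$ is the function obtained by applying to $f$ all the factors of \eqref{eq:prod} to the left of $Z_{I_k}$, and $\nu_k$ is obtained from $g$ and the factors to the right. Both are defined pointwise, because the factors adjacent to $Z_{I_k}$ are heat kernels.

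We now choose exponents $q<q_*<r$. If $d=1$ we ask only that $q>3$. If $d=2$ we take $2<q<q_*<3$, with $q_*$ so close to $2$ that the number $\vartheta$ defined by $1/q_*=(1-\vartheta)/2+\vartheta/r$ is less than $1/16$.

\begin{prop}\label{prop:long}
For fixed $\tau,f,g$, uniformly in $k$ and $x$,
\[
\|\mu_k(x)\|_q+\|\nu_k(x)\|_q\le e^{o(n)}e^{-|x|}\qquad\text{as }n\to\infty.
\]
\end{prop}

\begin{proof}
By time reversal it suffices to consider $\mu_k$. Let $J$ be the set of $j\in\{1,\dots,n\}$ such that the ancestor of $I_k$ in generation $j$ is a right child, and for $j\in J$ let $L_j$ be its left sibling. The $L_j$ appear from left to right as $j$ increases, each is followed by a gap of length $\gamma_j$, and together they contain exactly $I_1,\dots,I_{k-1}$. Let $B_j$ be the product of the factors of \eqref{eq:prod} that lie inside $L_j$. By Lemma \ref{lem:cond}, $B_j$ is a conditional expectation of $Z_{L_j}$. The function $\mu_k$ is obtained from $P_\tau f$ by applying in turn, for $j\in J$, the independent maps
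\[
m\mapsto m',\qquad m'(y)=\int m(x)B_j(dx,dz)\,p_{\gamma_j}(y-z).
\]
Minkowski's inequality given $B_j$, followed by Jensen's inequality and translation invariance, shows that
\[
\sup_y\|m'(y)\|_{q_*}\le\|W_j\|_{q_*}\sup_x\|m(x)\|_{q_*},\qquad W_j:=Z_{s_j}(1,p_{\gamma_j}).
\]
Since $\E[W_j]=1$, we deduce that $\sup_x\|\mu_k(x)\|_{q_*}\le\|f\|_\infty\prod_{j=1}^n\|W_j\|_{q_*}$.

By \eqref{eq:small}, $\|W_j\|_r\le Cn^3$ for every $j$. So the factors with $j<\sqrt n$ contribute at most $(Cn^3)^{\sqrt n}=e^{o(n)}$. Now let $j\ge\sqrt n$. If $d=2$, Lemma \ref{lem:var} gives $\Var W_j\le C(\log n)/\sqrt n$, so that $\|W_j-1\|_2\le Cn^{-1/5}$. By interpolation,
\[
\|W_j-1\|_{q_*}\le Cn^{3\vartheta-(1-\vartheta)/5}\to0 .
\]
If $d=1$, then $\|W_j-1\|_2\le C2^{-\sqrt n/4}$, and interpolation gives the same conclusion for any $q_*<r$. Hence these factors contribute $(1+o(1))^n$, and $\sup_x\|\mu_k(x)\|_{q_*}\le e^{o(n)}$.

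Finally, $\E[\mu_k]=P_tf$ for some $t\in[\tau,1]$, and this function has Gaussian decay uniformly in $t$. Interpolating between $L^1(\P)$ and $L^{q_*}(\P)$ gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unique}}

By (ii), the finite-dimensional distributions of a flow are determined by the laws of its single increments. By stationarity and \eqref{eq:scale}, it is therefore enough to show that $Z_1$ and $Z_1'$ have the same law. This will follow if $\E[e^{iX}]=\E[e^{iX'}]$ for every finite sum
\[
X=\sum_l\alpha_lZ_1(f_l,g_l),\qquad\alpha_l\in\R,\quad 0\le f_l,g_l\in C_c(\R^d),
\]
where $X'$ is the same sum for $Z'$. We take $Z$ and $Z'$ independent, with a common exponent $r$.

Let $X_k$ be the sum obtained from $X$ by replacing $Z_1$ with the product \eqref{eq:prod}, built from $Z$ on $I_1,\dots,I_k$ and from $Z'$ on $I_{k+1},\dots,I_N$. By Lemma \ref{lem:cantor}, it suffices to prove that $\E[e^{iX_N}]-\E[e^{iX_0}]\to0$ as $n\to\infty$, for each fixed $\tau$.

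Let $\mu_k^l$ be built from $f_l$ and $Z$, and $\nu_k^l$ from $g_l$ and $Z'$. Then $X_k=A_k+\Xi_k$ and $X_{k-1}=A_k+\Xi_k'$, where
\[
A_k=\sum_l\alpha_lP_\delta(\mu_k^l,\nu_k^l),\qquad \Xi_k=\sum_l\alpha_l(Z_{I_k}-P_\delta)(\mu_k^l,\nu_k^l),
\]
and $\Xi_k'$ is defined like $\Xi_k$ with $Z'_{I_k}$ in place of $Z_{I_k}$. Condition on the increments over the other intervals. Then $A_k$ is fixed, and $\Xi_k,\Xi_k'$ are centred. They have the same conditional variance, since $Z$ and $Z'$ have the same $Q_\delta$. With $\bar q=\min(q,3)$, we have $|e^{ix}-1-ix+x^2/2|\le|x|^{\bar q}$, and so
\begin{equation}\label{eq:lind}
\big|\E[e^{iX_N}]-\E[e^{iX_0}]\big|\le\sum_{k=1}^N\big(\E[|\Xi_k|^{\bar q}]+\E[|\Xi_k'|^{\bar q}]\big).
\end{equation}
We bound each term using Lemma \ref{lem:block} and Proposition \ref{prop:long}, noting that $\log(1/\delta)=O(n)$. If $d=2$, then $\bar q=q$ and $\E[|\Xi_k|^q]\le e^{o(n)}\delta^{q/2}$. If $d=1$, then $\E[\Xi_k^2]\le e^{o(n)}\delta$ and $\E[|\Xi_k|^q]\le e^{o(n)}\delta^{(q-1)/2}$, so H\"older's inequality gives
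\[
\E[|\Xi_k|^3]\le e^{o(n)}\delta^{1+\frac{q-3}{2(q-2)}} .
\]
The same bounds hold for $\Xi'_k$. In both dimensions each term of \eqref{eq:lind} is thus at most $e^{o(n)}\delta^{1+c}$ for some $c>0$. Since $N=2^n$ and $\delta\le2^{-n}$, the sum tends to $0$. \qed

\section{Proof of Theorems \ref{thm:2d} and \ref{thm:1d}}\label{sec:concl}

It remains to check that the known flows satisfy our assumptions and realise every possible $H$. We quote the following properties of the limits of \eqref{eq:FK}.
\begin{itemize}
\item $\mathrm{SHF}(\theta)$ has stationary independent increments, mean $P_{t-s}$ and finite moments of all orders, and it is not deterministic. Its rescaling \eqref{eq:scale} is $\mathrm{SHF}(\theta+2\log\ell)$. See \cite[Proposition 1.5, Corollaries 1.6 and 1.8]{Tsai}. The convergence required in (ii) holds in $L^2$ \cite[Section 2.2]{CM}.
\item $\mathrm{SHE}(\beta)$ has stationary independent increments, mean $P_{t-s}$ and finite moments of all orders, and it is not deterministic. Its rescaling is $\mathrm{SHE}(\beta\sqrt\ell)$. It has a density that satisfies the Chapman--Kolmogorov equation and maps each function in $C_c(\R)$ into $L^2(\R)$ almost surely, which gives the convergence in (ii). See \cite{BC95,AJRS}.
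\end{itemize}

\begin{lemma}\label{lem:examples}
$\mathrm{SHF}(\theta)$ and $\mathrm{SHE}(\beta)$ satisfy Assumptions \ref{ass} for every $r$.
\end{lemma}

\begin{proof}
Only the symmetries of $Y_t$ and locality remain to be proved. The law of $\xi_\eta$ on $[0,t]\times\R^d$ is invariant under $(s,x)\mapsto(s,x+a+(b-a)s/t)$ and under $(s,x)\mapsto(t-s,x)$. These maps send Brownian bridges to Brownian bridges. So the expectation in \eqref{eq:FK}, as a function of $(x,y)$, has the symmetries in (iii), and these pass to the limit.

For (iv), define $Z^{\eta,U}$ by inserting in \eqref{eq:FK} the indicator that $B$ stays in $U$ during $[0,t]$. Then $Z^{\eta,U}\le Z^\eta_t$ and $\E[Z^{\eta,U}]=P_t^U$. Moreover, $Z^{\eta,U}$ depends only on the noise within distance $C\eta$ of $U$, so $Z^{\eta,U_1},\dots,Z^{\eta,U_m}$ are independent for small $\eta$. The family $(Z_t^\eta,Z^{\eta,U_1},\dots,Z^{\eta,U_m})$ is vaguely tight, by its first moments, and we take a subsequential limit. This preserves the inequalities and the independence. For nonnegative $F\in C_c(\R^{2d})$, the variables $Z_t^\eta(F)$ converge in law and have the same mean as their limit, so they are uniformly integrable. They dominate $Z^{\eta,U_i}(F)$, so the means of the latter are preserved as well.
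\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:2d} and \ref{thm:1d}]
Suppose that $Z$ is not the heat flow. By Proposition \ref{prop:H}, its operator $H$ is determined by an eigenvalue $\lambda_0>0$. By Lemma \ref{lem:examples}, the same proposition applies to $\mathrm{SHF}(0)$ if $d=2$, and to $\mathrm{SHE}(1)$ if $d=1$. As this flow is not deterministic, it has an eigenvalue $\lambda_0'>0$. Exactly one of its rescalings, the one with $\ell^2=\lambda_0/\lambda_0'$, has the same operator as $Z$. By Proposition \ref{prop:unique}, that rescaling has the same law as $Z$.
\end{proof}

\section{Proof of Theorem \ref{thm:3d}}\label{sec:3d}

For $d\ge4$ the theorem is contained in Proposition \ref{prop:H}. So let $d=3$, and suppose for a contradiction that \eqref{eq:res} holds.

The second moment of $Z$ describes a pair of interacting paths. If it comes from a random measure with more than two moments, then each path, taken alone, must have a law close to that of Brownian motion. We will see that the interaction biases the quadratic variation of one path, by a fixed number of standard deviations at every dyadic scale. The use of a quadratic statistic to detect such a marginal effect comes from the study of pinning models \cite{GLT}, and in particular of the three-dimensional random walk pinning model \cite{BT,BS}.

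Let $e_t(\rho)=(\pi t)^{-1/2}e^{-\rho^2/4t}$, whose Laplace transform in $t$ is $e^{-\sqrt\lambda\rho}/\sqrt\lambda$. Since $G_\lambda(u)=e^{-\sqrt\lambda|u|}/(4\pi|u|)$, we obtain from \eqref{eq:D} the known formula for the density of $D_t$:
\begin{equation}\label{eq:D3}
D_t(u,v)=\frac{\tilde e_t(|u|+|v|)}{4\pi|u||v|},\qquad \tilde e_t(\rho)=e_t(\rho)+a\int_0^\infty e^{az}e_t(\rho+z)\,dz .
\end{equation}
As $e_t$ is strictly decreasing, $\tilde e_t>0$ whatever the sign of $a$. Also $|\tilde e_t-e_t|\le C\sqrt t\,e_t$ for $t\le1$.

Fix nonnegative $\zeta,\ph\in C_c(\R^3)$ of integral one, and let $w_s=K_s\ph$ for $s\in[1,2]$. Functions in $H^2(\R^3)$ are bounded, so \eqref{eq:dom} gives
\begin{equation}\label{eq:w}
w_s(u)=\frac{\sigma_s}{4\pi|u|}+O(1),
\end{equation}
uniformly in $u$ and $s$. Letting $u\to0$ in \eqref{eq:D3} shows that $\sigma_s=\int\tilde e_s(|v|)\ph(v)|v|^{-1}dv$. In particular $\sigma_s\ge c>0$ on $[1,2]$.

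Let $N=2^n$ and $t_k=1+k/N$ for $0\le k\le N$. We define a finite measure $\Theta$ on sequences $x=(x_{t_0},\dots,x_{t_N})$ by setting $x_{t_k}=\bar x_{t_k}+u_k/2$ under the following product measure. The process $\bar x$ is a Brownian motion with transition kernel $P_{t/2}$ and density $\zeta$ at time $0$, and $(u_0,\dots,u_N)$ has density
\begin{equation}\label{eq:chain}
w_1(u_0)\,K_{1/N}(u_0,u_1)\cdots K_{1/N}(u_{N-1},u_N)\,w_1(u_N).
\end{equation}

\begin{lemma}\label{lem:ac}
Let $m=(r-1)/(r-2)$ and let $B$ be a standard Brownian motion. There is $C$, independent of $n$, such that every nonnegative continuous function $F$ of the increments of $x$ satisfies
\[
\int F\,d\Theta\le C\|F(B_{t_0},\dots,B_{t_N})\|_m .
\]
\end{lemma}

\begin{proof}
Choose a nonnegative $f\in C_c(\R^3)$ such that $\zeta(\bar x)\ph(u)\le f(x_1)f(x_2)$. We start $B$ at time $0$ from the density proportional to $f$. By monotone convergence, it suffices to prove the inequality for nonnegative $F\in C_c((\R^3)^{N+1})$. Define a random measure $\Pi^\eps$ by
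\begin{multline*}
\Pi^\eps(F)=\int f(z)\,Z_{0,1}(dz,dy_0)\,p_\eps(z_0-y_0)\prod_{k=1}^N\Big[Z_{t_{k-1},t_k}(dz_{k-1},dy_k)\,p_\eps(z_k-y_k)\Big]\\
\times Z_{2,3}(dz_N,dy)\,F(z_0,\dots,z_N).
\end{multline*}
By stationarity and Lemma \ref{lem:cond}, the total mass $\Pi^\eps(1)$ has the law of a conditional expectation of $Z_{3+(N+1)\eps}(f,1)$. So \eqref{eq:small} gives $\|\Pi^\eps(1)\|_r\le C$ for $\eps\le1/(N+1)$, with $C$ independent of $n$. H\"older's inequality for the measure $\P(d\omega)\Pi^\eps(\omega;\cdot)$ gives
\[
\E[\Pi^\eps(F)\Pi^\eps(1)]\le\E[\Pi^\eps(F^m)]^{1/m}\,\E[\Pi^\eps(1)^r]^{1/(r-1)} .
\]
As $\eps\to0$, $\E[\Pi^\eps(F^m)]$ converges to $\|f\|_{L^1}\|F(B_{t_0},\dots,B_{t_N})\|_m^m$.

By independence, the left-hand side is the integral of $F$, evaluated on the first of two paths, against a chain of kernels $Q$ separated by factors $P_\eps\otimes P_\eps$. The initial weight is $f\otimes f$ and the final weight is $1$. We decrease the integral by replacing these weights with $\zeta(\bar x)\ph(u)$ and $\ph(v)/\|\ph\|_\infty$. By \eqref{eq:K}, the chain then factorises. Its centre of mass is a Gaussian chain that converges in law to $(\bar x_{t_k})$. Up to the factor $\|\ph\|_\infty^{-1}$, its relative part integrates a product of functions $\chi_0,\dots,\chi_N\in C_c(\R^3)$ to
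\[
\langle\ph,\,K_1P_{2\eps}\,\chi_0\,K_{1/N}P_{2\eps}\,\chi_1\cdots K_{1/N}P_{2\eps}\,\chi_N\,K_1\ph\rangle .
\]
All these operators are bounded on $L^2$, and $P_{2\eps}\to1$ strongly, so the relative part converges vaguely to \eqref{eq:chain}. Hence $\liminf_{\eps\to0}\E[\Pi^\eps(F)\Pi^\eps(1)]\ge\|\ph\|_\infty^{-1}\int F\,d\Theta$.
\end{proof}

\begin{lemma}\label{lem:bias}
Uniformly in $n$ and in grid times $s<s+h$,
\[
\int\big(|x_{s+h}-x_s|^2-3h\big)\,d\Theta=-\tfrac23\pi^{-3/2}\sigma_s\sigma_{3-s-h}\,h^{3/2}+O(h^2).
\]
\end{lemma}

\begin{proof}
Write $w=w_s$, $w'=w_{3-s-h}$, and let $\sigma,\sigma'$ be their coefficients in \eqref{eq:w}. The increment of $\bar x$ is centred with second moment $3h/2$. So the left-hand side equals
\[
\frac14\iint\big(|u-v|^2-6h\big)\,w(u)K_h(u,v)w'(v)\,du\,dv .
\]
We split $K_h=P_{2h}+D_h$ in the double integral.

The function $(|u|^2-6h)p_{2h}(u)$ has Fourier transform $-4h^2|k|^2e^{-h|k|^2}$. We insert the expression \eqref{eq:dom} for $\hat w$ and $\hat w'$. The terms containing $\hat F$ or $\hat F'$ are $O(h^2)$ by Cauchy--Schwarz, because $|k|^2(\lambda+|k|^2)^{-2}$ is bounded and square integrable on $\R^3$. The remaining term is
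\[
-\frac{4h^2\sigma\sigma'}{2\pi^2}\int_0^\infty\frac{k^4e^{-hk^2}}{(\lambda+k^2)^2}\,dk=-\pi^{-3/2}\sigma\sigma'h^{3/2}+O(h^2).
\]

For $D_h$ we use \eqref{eq:D3} and \eqref{eq:w}. By the change of variables $(u,v)\mapsto\sqrt h(u,v)$, the bounded terms in \eqref{eq:w} and the difference $\tilde e_h-e_h$ contribute $O(h^2)$. In the main term we pass to polar coordinates, with $\alpha=|u|$ and $\alpha'=|v|$. The angular average of $|u-v|^2$ is $\alpha^2+\alpha'^2$, so this term equals
\begin{align*}
\frac{\sigma\sigma'}{4\pi}\int_0^\infty\!\!\int_0^\infty(\alpha^2+\alpha'^2-6h)\,e_h(\alpha+\alpha')\,d\alpha\,d\alpha'
&=\frac{\sigma\sigma'}{4\pi}\int_0^\infty\big(\tfrac23\rho^3-6h\rho\big)e_h(\rho)\,d\rho\\
&=-\tfrac53\pi^{-3/2}\sigma\sigma'h^{3/2}.
\end{align*}
Adding the two contributions and dividing by $4$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}]
For $j\le n$, let
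\[
T_j(x)=2^{j/2}\sum_{k=0}^{2^j-1}\Big(|x_{1+(k+1)2^{-j}}-x_{1+k2^{-j}}|^2-3\cdot2^{-j}\Big).
\]
By Lemma \ref{lem:bias}, there are $j_0$ and $c>0$, independent of $n$, such that $\int T_j\,d\Theta\le-c$ for $j_0<j\le n$. Hence $S_n=\sum_{j_0<j\le n}T_j$ satisfies
\[
\int|S_n|\,d\Theta\ge c(n-j_0).
\]
For Brownian motion, the $T_j(B)$ belong to the second Wiener chaos, and a direct computation gives $\E[T_i(B)T_j(B)]=6\cdot2^{-|i-j|/2}$. So $\|S_n(B)\|_2\le C\sqrt n$. All moments are comparable in a fixed chaos, so $\|S_n(B)\|_m\le C\sqrt n$ too. Lemma \ref{lem:ac} with $F=|S_n|$ now gives $c(n-j_0)\le C\sqrt n$, which is false for large $n$. Therefore $H=\Delta$, and $Z$ is the heat flow.
\end{proof}

\section{Open problems}\label{sec:open}

Time reversal enters our argument mainly through the symmetry of $K_t$, which leads to a self-adjoint generator. Without it, one would have to exclude interactions that make the endpoints of two paths coincide while leaving their starting points diffuse.

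\begin{problem}
Do Theorems \ref{thm:2d}, \ref{thm:1d} and \ref{thm:3d} hold without invariance under time reversal?
\end{problem}

Galilean invariance is what separates the centre of mass from the relative motion in \eqref{eq:K}. If it is dropped, the sticky flows of \cite{LJR} have to be taken into account, and the list should become longer.

\begin{problem}
Classify the flows that satisfy (i), (ii) and (iv) and are invariant only under translations of space and time.
\end{problem}

Finally, locality and Galilean invariance still make sense at zero temperature, where products of kernels become max-plus convolutions. Our method relies on linearity and says nothing in that setting.

\begin{problem}
Is the directed landscape characterised by independent increments, locality and its symmetries?
\end{problem}

\end{document}
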